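\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\br}{\bar\rho}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\mA}{m_{\mathrm A}}
\newcommand{\mC}{m_{\mathrm C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{On Almost Global Inhibition of Rayleigh--Taylor Instability\\ by a Horizontal Magnetic Field\\ in an Ideal MHD Fluid without Damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

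\begin{document}
\maketitle

\begin{abstract}
The known nonlinear proofs that a horizontal magnetic field inhibits the Rayleigh--Taylor (RT) instability rely on viscosity or on a damping term. We study the two-dimensional inhomogeneous incompressible magnetohydrodynamic (MHD) equations with no dissipation at all, in an infinite slab whose density increases with height. We find a second critical field strength $\mA$, larger than the classical one. If $|m|>\mA$, then localized perturbations of size $\ve$ that are analytic in the horizontal variable stay smooth and of size $\ve$ up to the time $\exp(\delta_0/(\ve\log^2\ve))$. During this time the density perturbation and the vertical components of the velocity and of the field decay like $t^{-1}$, up to logarithms. The decay is caused by the phase mixing of Alfv\'en waves, and we show that it fails for $|m|<\mA$. Stability for all time remains open.
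\end{abstract}

\section{Introduction}

A heavy fluid that rests on a lighter one overturns under gravity. This is the RT instability \cite{Ray,Tay}. In a perfectly conducting fluid the overturning has to bend the magnetic field lines, and the competition between buoyancy and magnetic tension has been studied since Kruskal--Schwarzschild \cite{KS}; see also \cite{Cha}. For the linearized two-dimensional (2D) problem, Wang \cite{W12} showed that a horizontal field wins once its strength exceeds a critical number.

The nonlinear theory was developed for dissipative fluids. For viscous fluids and non-horizontal fields we refer to \cite{W19,JJ}. The first nonlinear result for a horizontal field in a slab is due to Jiang--Jiang--Zhao \cite{JJZ}. They added a damping force $-a\rho v$ to the inviscid 2D equations and proved stability above a critical number $\mC$ and instability below it. They then treated viscous fluids with Navier boundary conditions \cite{JJZ2}. The instability theorem of \cite{JJZ} allows $a=0$, but its stability theorem needs $a>0$. This leaves the question whether the magnetic field can inhibit the instability by itself.

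For ideal MHD with constant density and no gravity, a uniform field is globally stable under localized perturbations. This was proved by Bardos--Sulem--Sulem \cite{BSS}; see \cite{HXY,CL,WZ} for further results and \cite{CL2,Cai} for free boundaries. In these works the Alfv\'en speed is constant. In the RT problem it varies with height. The two families of Alfv\'en waves are then coupled by the pressure already at the linear level, and neighboring field lines drift out of phase, so that vorticity and current grow. This phase mixing is classical in plasma physics \cite{TG,HP}. Its damping effect was proved for linearized equations without gravity by Ren--Zhao \cite{RZ}, Liu--Masmoudi--Zhai--Zhao \cite{LMZZ} and Li \cite{Li}. The closest nonlinear results known to us are Knobel's stability theorem for Couette flow on a time interval of length $\ve^{-1}$ (see the account in \cite{Li}) and the theorem of Cai--Han--Zhao \cite{CHZ} on sheared fields in a viscous fluid.

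In this paper we prove that the field inhibits the RT instability in the ideal fluid for an exponentially long time, and that phase mixing returns the field lines to their horizontal position. To our knowledge this is the first long-time nonlinear inhibition result for a horizontal field without dissipation. The ideal problem has three regimes:
\begin{center}
\begin{tabular}{|c|l|}
\hline
$|m|<\mC$ & exponentially growing linear modes\\ \hline
$\mC<|m|<\mA$ & no growing modes, but undamped trapped waves (Theorem \ref{thm2})\\ \hline
$|m|>\mA$ & almost global nonlinear stability and damping (Theorem \ref{thm1})\\ \hline
\end{tabular}
\end{center}

\subsection{Mathematical formulation for the ideal magnetic RT problem}

In the slab $\Omega=\R\times(0,h)$ we consider
\begin{equation}\label{mhd}
\begin{cases}
\rho_t+v\cdot\nabla\rho=0,\\
\rho(v_t+v\cdot\nabla v)+\nabla\Pi=\lambda M\cdot\nabla M-\rho g\mathbf e_2,\\
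M_t+v\cdot\nabla M=M\cdot\nabla v,\\
\operatorname{div}v=\operatorname{div}M=0,\qquad v_2|_{\partial\Omega}=M_2|_{\partial\Omega}=0 .
\end{cases}
\end{equation}
Here $\rho$, $v$, $M$ and $\Pi$ are the density, the velocity, the magnetic field and the total pressure, and $\lambda,g>0$ are constants. We perturb the equilibrium $(\br(x_2),0,\bar M)$, where $\bar M=(m,0)$ and
\begin{equation}\label{prof}
\br\in C^\infty[0,h],\qquad \br>0,\qquad \br'>0\quad\text{on }[0,h].
\end{equation}
The classical critical number of the infinite slab and the new one are defined by
\begin{equation}\label{crit}
\lambda\mC^2=\sup_{\Phi\in H_0^1(0,h)}\frac{g\int\br'\Phi^2}{\int|\Phi'|^2},\qquad
\lambda\mA^2=\sup_{\Phi\in H^1(0,h),\ \Phi(0)=0}\frac{g\int\br'\Phi^2}{\int(1-\br/\br(h))|\Phi'|^2}.
\end{equation}
They satisfy
\[
\frac{\mC^2}{1-\br(0)/\br(h)}\le\mA^2\le\frac{gh\br(h)}{\lambda}.
\]
The upper bound follows from $\Phi(y)^2\le h\int_0^y|\Phi'|^2$ and Fubini's theorem.

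As in \cite{JJZ}, the initial density and field are obtained by displacing the equilibrium. The initial field lines are the graphs $x_2=y+\varphi^0(x_1,y)$, $0\le y\le h$, and $\psi^0$ is the stream function of the velocity. Thus, at the point $(x,y+\varphi^0(x,y))$,
\begin{equation}\label{data}
\rho^0=\br(y),\qquad M^0=\frac{m\,(1,\varphi^0_x)}{1+\varphi_y^0},\qquad
v^0=\frac{\psi_y^0\,(1,\varphi^0_x)}{1+\varphi_y^0}-\psi^0_x\mathbf e_2 .
\end{equation}

\subsection{Reformulation in flux coordinates}

We measure length in units of $h$, velocity in units of $\sqrt\lambda|m|$ and the field in units of $m$. This gives $h=\lambda=m=1$ and replaces $g$ by $gh/(\lambda m^2)$. We use these units in all proofs. The Alfv\'en speed is $c(y)=\br(y)^{-1/2}$.

We look for a solution of the form \eqref{data} at every time, with functions $\varphi(t,x,y)$ and $\psi(t,x,y)$ that vanish at $y=0,1$. Then $v$ and $M$ are divergence-free and tangent to the walls. The relation $\varphi_t+\psi_x=0$ says that the flux function $y$ is transported by $v$, so it gives the equations for $\rho$ and $M$. Put
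\[
J=1+\varphi_y,\quad U=(\psi_y,-\psi_x),\quad B=(-\varphi_y,\varphi_x),\quad r^\pm=U\mp cB,\quad F=U_t-c^2B_x ,
\]
and $r=(r^+,r^-)$. Since $B_t=U_x$, we have
\begin{equation}\label{trans}
(\partial_t\pm c\,\partial_x)r^\pm=F .
\end{equation}

It remains to rewrite the momentum equation. Let $H=J(v_t+v\cdot\nabla v-c^2M\cdot\nabla M)$. In the variables $(t,x,y)$ it equals $\partial_t(Jv)+\partial_x(U_1v-c^2M)$. With $N_0=r_1^+r_1^-/J$ we have $(U_1^2-c^2)/J=N_0-c^2(1+B_1)$. Using also $J_t=-\partial_xU_1$, we find
\begin{equation}\label{H}
\begin{aligned}
&H_1=F_1+\partial_xN_0,\qquad H_2=F_2+N_2,\\
&N_2:=-B_1F_2+B_2H_1+r_1^+\partial_xr_2^-+r_1^-\partial_xr_2^++N_0\,\partial_xB_2 .
\end{aligned}
\end{equation}
The momentum equation reads $\br H+(J\Pi_x-\varphi_x\Pi_y,\ \Pi_y)=-g\br J\mathbf e_2$. For $q=\Pi+g\br\varphi+g\int_0^y\br$ it becomes
\begin{equation}\label{mom}
\br(H_1+B_2H_2)+Jq_x=0,\qquad \br H_2+q_y=g\br'\varphi .
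\end{equation}
Hence, as long as $J>0$, the problem \eqref{mhd}, \eqref{data} is equivalent to the linear system
\begin{equation}\label{lin}
\begin{cases}
\varphi_t+\psi_x=0,\\
\br F+(q_x,q_y)-g\br'\varphi\,\mathbf e_2=\br f,\\
(\varphi,\psi)|_{y=0,1}=0,\qquad(\varphi,\psi)|_{t=0}=(\varphi^0,\psi^0),
\end{cases}
\end{equation}
with the nonlinear source
\begin{equation}\label{source}
f=-(\partial_xN_0+N_1,\ N_2),\qquad N_1:=B\cdot H/J .
\end{equation}

\subsection{Notations}

\begin{enumerate}
\item[(1)] We write $\jb n=(1+n^2)^{1/2}$, $u=\int e^{ikx}\hat u(k)\dd k$, $K=1+|k|$ and $S=t\partial_t+x\partial_x$. We use the slowly growing weight $w(n)=\log(e+\log(1+|n|))$. For a time $T\ge e$ we put
\[
\gamma=1/T,\qquad L=\log T,\qquad\Lambda=w(T),\qquad\cD=(\gamma+\partial_x)^{-1}.
\]
Constants in $\lesssim$ do not depend on $T$, $t$, $k$ or $\ve$.

\item[(2)] Fix $\kappa\in(0,1)$ and let $\Sigma=\{x\in\mathbb C:|\operatorname{Im}x|<\kappa(h+|\operatorname{Re}x|)\}$. The data class $\mathcal G$ consists of the real functions $u\in C_b^\infty(\overline\Omega)$ that vanish on $\partial\Omega$ and extend holomorphically in $x$ to $\Sigma$ with
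\[
\|u\|_{\mathcal G}:=\sup_{x\in\Sigma}(1+|x|)^3\|u(x,\cdot)\|_{H^2(0,h)}<\infty .
\]
An example is $e^{-x^2}\Phi(y)$ with $\Phi$ smooth and $\Phi(0)=\Phi(h)=0$.

\item[(3)] By \eqref{prof}, $z=c(y)$ is a smooth coordinate, with range $I=[c(1),c(0)]$. We define the Wiener norms
\[
\|u\|_{A_K}=\inf\Big\{\int w(n/K)|\check u(n)|\dd n:\ u=\int e^{inz}\check u(n)\dd n\text{ on }I\Big\},\qquad\|u\|_k=K\|u\|_{A_K}.
\]
Note that $\|u\|_{L^\infty}\le\|u\|_{A_K}\lesssim\|u\|_{H^1}$. For functions of $(x,y)$ we set
\[
\|u\|_Y=\int\|\hat u(k)\|_k\dd k,\quad\|u\|_X=\|u\|_Y+\operatorname*{ess\,sup}_k\|\hat u(k)\|_k,\quad
\|u\|_Z=\int\frac{\|\hat u(k)\|_k}{\gamma+|k|}\dd k .
\]

\item[(4)] For $W\in\{X,Y,Z\}$ we define the power series
\[
[u]^W(t,\theta)=\sum_{j,l\ge0}\frac{\theta^{j+l}}{j!\,l!}\|\partial_x^jS^lu(t)\|_W,\qquad[u]_i^W=(1+\partial_\theta)^i[u]^W .
\]
We write $a\ll b$ for the coefficientwise inequality of series in $\theta$. We write $a\preceq b$ if $a\ll\Gamma b$ for a fixed series $\Gamma\gg0$ that converges on $[0,2\theta_0]$. Here $\theta_0>0$ is a small constant. Note that $a\preceq b$ implies $(1+\partial_\theta)^ia\lesssim(1+\partial_\theta)^ib$ on $[0,\theta_0]$.
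\end{enumerate}

\subsection{Main results}

We call a solution smooth if $(\rho,v,M)\in W^{1,1}_tC_b^n(\overline\Omega)$ for every $n$.

\begin{thm}[Almost global stability and damping]\label{thm1}
Assume \eqref{prof} and fix $m_1>\mA$. There are positive constants $\ve_0,\delta_0,C$, depending only on $g,\lambda,h,\br,\kappa,m_1$, with the following property. Let $|m|\ge m_1$, and let $\varphi^0,\psi^0\in\mathcal G$ satisfy
\[
\|\varphi^0\|_{\mathcal G}+|m|^{-1}\|\psi^0\|_{\mathcal G}\le\ve\le\ve_0 .
\]
Then \eqref{mhd}, \eqref{data} has a smooth solution on the interval
\[
0\le|m|t\le T:=\exp\Big(\frac{\delta_0}{\ve\log^2\ve}\Big),
\]
and on this interval
\begin{align}
\|(v,M-\bar M)(t)\|_{L^\infty}&\le C|m|\ve,\label{est1}\\
\|(v_2,M_2)(t)\|_{L^\infty}&\le C|m|\ve\,\frac{\log(2+|m|t)}{1+|m|t},\label{est2}\\
\|\rho(t)-\br\|_{L^\infty}+\|\varphi(t)\|_{L^\infty}&\le C\ve\,\frac{\log^2(2+|m|t)}{1+|m|t}.\label{est3}
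\end{align}
\end{thm}

The constants are uniform in $m$. Taking $\ve=(1+\|\psi^0\|_{\mathcal G})/|m|$ gives a result for large data.

\begin{cor}
Let $\varphi^0=0$ and let $\psi^0\in\mathcal G$ be of any size. There is $\delta_1>0$ such that, for all large $|m|$, the solution stays smooth and satisfies \eqref{est1}--\eqref{est3} for $t\le\exp(\delta_1|m|/\log^2|m|)$.
\end{cor}

\begin{rem}
Theorem \ref{thm1} falls short of global stability. Our proof loses radius of analyticity at a rate of about $\ve/t$, and the walls cost a further power of $\log\log T$. We do not know whether the solution is global, or whether Sobolev data suffice. We also need the two families of Alfv\'en waves to separate, so the periodic slab of \cite{JJZ} is not covered.
\end{rem}

We now describe the proof. Its core is a linear estimate, valid for all time: the force $F$ in \eqref{trans} is \emph{integrable in time} with values in a Wiener algebra in the variable $z=c(y)$, with no loss of derivatives (Proposition \ref{pro:lin}). Phase mixing acts on this algebra as a translation of frequencies. The norms therefore hardly see the growth of vorticity and current. By \eqref{H} and \eqref{source}, every nonlinear term contains either $F$ or a product of two waves that travel in opposite directions. Terms of the first kind are integrable at once. Terms of the second kind gain a factor $1/t$ at the price of one scaling derivative $S$, and we pay this price by lowering the radius of analyticity.

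The use of $S$ for null forms goes back to Klainerman \cite{Kla}. The shrinking radius is the device of the abstract Cauchy--Kovalevskaya theorem \cite{Nir}. Wiener's lemma has been used to obtain $L^1$-in-time bounds for Schr\"odinger equations by Beceanu \cite{Bec}.

The number $\mA$ in Theorem \ref{thm1} cannot be lowered.

\begin{thm}[Failure of damping]\label{thm2}
Assume \eqref{prof} and $0<|m|<\mA$. There is $\psi^*\in\mathcal G$ for which the following is impossible: there exist $\alpha>1/2$, $C>0$, sequences $\ve_n\to0$ and $T_n\to\infty$, and smooth solutions on $[0,T_n]$ with $(\varphi^0,\psi^0)=(0,\ve_n\psi^*)$, such that
\[
\|(\rho-\br,v,M-\bar M)(t)\|_{L^\infty}\le C\ve_n,\qquad\|v_2(t)\|_{L^\infty}\le C\ve_n(1+t)^{-\alpha}\quad\text{on }[0,T_n].
\]
\end{thm}

Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec2} and \ref{sec3}. The linear estimate is proved in Section \ref{sec4}, and Appendix \ref{app} contains a lemma on Fourier integrals that is used there.

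\section{Proof of Theorem \ref{thm1}}\label{sec2}

In our units the assumption $|m|\ge m_1$ says that $g$ lies in a fixed interval $[0,g_1]$ on which
\begin{equation}\label{notrap}
g\int_0^1\br'|\Phi|^2\le\frac{\mA^2}{m_1^2}\int_0^1\Big(1-\frac{\br}{\br(1)}\Big)|\Phi'|^2\qquad\text{for }\Phi\in H^1(0,1),\ \Phi(0)=0 .
\end{equation}
After a Fourier transform in $x$ and elimination of $q$, the system \eqref{lin} is a linear ODE for $(\hat\varphi,\hat\psi)$ in $H_0^1\times H_0^1$. Its generator is bounded and depends smoothly on $k\in\R$. In particular it is uniquely solvable.

\begin{pro}\label{pro:lin}
Assume \eqref{notrap}. For all $k\neq0$ and $t>0$, the solution of \eqref{lin} satisfies
\[
\int_0^t\|\hat F\|_k\lesssim\|\hat r(0)\|_k+\int_0^t\Big(\|\hat f_1\|_k+\frac{|k|}{K}\|\hat f_2\|_k\Big),
\]
uniformly in $g\in[0,g_1]$.
\end{pro}

We postpone the proof to Section \ref{sec4}.

\subsection{Preliminary estimates}

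\begin{lem}\label{lem:alg}
Multiplication by a smooth function of $y$ and the map $u\mapsto\int_0^yu$ are bounded on $X$, $Y$ and $Z$. Moreover, for $W\in\{X,Y,Z\}$,
\begin{gather}
[uv]^X\preceq[u]^Y[v]^X,\qquad[Su]^W+[\partial_xu]^W\preceq\partial_\theta[u]^W,\qquad[u/t]^W\preceq t^{-1}[u]^W,\label{alg1}\\
[\cD u]^Y\preceq[u]^Z\preceq L[u]^X,\qquad[\partial_xu]^Z\preceq[u]^Y,\qquad[\partial_x\cD u]^X+[\gamma\cD^2u]^Y\preceq[u]^X.\label{alg2}
\end{gather}
\end{lem}

\begin{proof}
On $[0,\infty)$ the weight $w\ge1$ is increasing and concave. Hence it is subadditive, and $Kw(n/K)$ increases with $K$. If $k=k_1+k_2$, then $K\le K_1K_2$, and therefore
\[
Kw((n_1+n_2)/K)\le2K_1K_2\,w(n_1/K_1)\,w(n_2/K_2).
\]
This gives $\|uv\|_k\le2\|u\|_{k_1}\|v\|_{k_2}$ and $\|uv\|_X\le2\|u\|_Y\|v\|_X$. The first assertion follows from the algebra property of $A_K$ and $H^1\subset A_K\subset L^\infty$. The bounds \eqref{alg1} follow from the Leibniz rule, $S^l\partial_x=\partial_x(S-1)^l$ and $St^{-1}=t^{-1}(S-1)$.

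On the Fourier side $S=t\partial_t-k\partial_k-1$. We have $|\gamma+ie^\zeta k|\gtrsim\gamma+|k|$ for complex $|\zeta|\le1$. Cauchy's estimate gives $|(k\partial_k)^l(\gamma+ik)^{-1}|\lesssim l!/(\gamma+|k|)$, and similar bounds hold for the other symbols in \eqref{alg2}. Now \eqref{alg2} follows from the Leibniz rule, $\int_{-1}^1(\gamma+|k|)^{-1}\dd k\lesssim L$ and $\int\gamma(\gamma+|k|)^{-2}\dd k=2$.
\end{proof}

\begin{lem}\label{lem:radius}
Let $a(t),b(t),d,e(t)\gg0$ be power series with $\int_0^ta+b(t)\preceq d+\int_0^te$ for $t\le t_1$. Let $\theta(t)\in(0,\theta_0]$ be absolutely continuous and nonincreasing. Write $a_i=((1+\partial_\theta)^ia)(t,\theta(t))$, and likewise for the other series. Then, for $i=0,1$,
\[
\int_0^{t_1}a_i+\sup_{[0,t_1]}b_i+\int_0^{t_1}|\theta'|\,b_{i+1}\lesssim d_i|_{t=0}+\int_0^{t_1}e_i .
\]
\end{lem}

\begin{proof}
Let $\mathsf m(t)$ be the coefficient of $\theta^n$ in $\Gamma\cdot(d+\int_0^te)$, and let $\omega(t)$ be the value of $(1+\partial_\theta)^i\theta^n$ at $\theta(t)$. Then $\omega'\le0\le\mathsf m'$, and
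\[
\omega(t)\mathsf m(t)+\int_0^t|\omega'|\,\mathsf m=\omega(0)\mathsf m(0)+\int_0^t\omega\,\mathsf m' .
\]
The left side bounds the contributions of $\theta^n$ to $b_i(t)$, to $\int|\theta'|\partial_\theta b_i$ and, after an integration by parts, to $\int a_i$. Sum over $n$ and use $\int|\theta'|\le\theta_0$.
\end{proof}

\subsection{Linear estimates in analytic norms}

\begin{lem}\label{lem:lin}
If $\theta_0$ is small, every solution of \eqref{lin} satisfies, for $t\le T$,
\begin{align}
\Lambda^{-1}[r]^X(t)+\int_0^t\big([F]^Y+L^{-1}[F]^Z\big)&\preceq[r]^X(0)+\int_0^t[f]^X,\label{L1}\\
\Lambda^{-1}[r]^Z(t)&\preceq[r]^Z(0)+\int_0^t\big([f_1]^Z+[f_2]^Y\big).\label{L2}
\end{align}
\end{lem}

\begin{proof}
The pair $S^l(\varphi,\psi)$ has the fields $(S^lr_1,(S+1)^lr_2)$ and the force $((S+1)^lF_1,(S+2)^lF_2)$. It solves \eqref{lin} with pressure $S^lq$, data $(x\partial_x)^l(\varphi^0,\psi^0)$ and source
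\begin{equation}\label{comm}
\big((S+1)^lf_1,\ \ S^lf_2+((S+2)^l-S^l)F_2\big).
\end{equation}
The differentiation is justified by Duhamel's formula, since the propagator is smooth in $(t,k)$.

Fix $k$ and put $\{u\}=\sum_l\theta^l\|\widehat{S^lu}\|_k/l!$. Replacing $S$ by $S\pm1$ in this series costs a factor $e^\theta$. Proposition \ref{pro:lin} therefore gives
\[
\int_0^t\{F\}\ll Ce^{3\theta}D+Ce^{2\theta}(e^{2\theta}-1)\int_0^t\{F\},\qquad D:=\{r\}(0)+\int_0^t\Big(\{f_1\}+\frac{|k|}K\{f_2\}\Big).
\]
The factor in front of the last integral vanishes at $\theta=0$. Iterating, we get $\int_0^t\{F\}\preceq D$ if $\theta_0$ is small. For $|t|\le T$, multiplication by $e^{ikzt}$ has norm at most $2\Lambda$ on $A_K$. Thus \eqref{trans}, applied to $S^l(\varphi,\psi)$, gives $\{r\}(t)\preceq\Lambda D$. Finally, multiply each coefficient by $|k|^j$, and integrate or take the supremum in $k$. For \eqref{L2} we use $|k|/K\le\gamma+|k|$.
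\end{proof}

Let $R=\cD r$, so that $(\partial_t\pm c\partial_x)R^\pm=\cD F$. We shall need a bound for $SR$ without the factor $L$ in \eqref{alg2}. It comes from the divergence structure in \eqref{source}.

\begin{lem}\label{lem:SR}
Let the data have size $\ve$ in $\mathcal G$, and let $f=-(\partial_xN_0+N_1,N_2)$ with any $N_0,N_1,N_2$. If $\theta_0$ is small, then $[r]^X(0)\preceq\ve$, and for $t\le T$
\[
\Lambda^{-1}[SR]^Y(t)\preceq\ve+\int_0^t(1+\partial_\theta)\big([f]^X+[N_0]^X+L[N_1]^X\big).
\]
For zero data the term $\ve$ is absent.
\end{lem}

\begin{proof}
For $u\in\mathcal G$ and small complex $\zeta$, the function $u(e^\zeta x,\cdot)$ is holomorphic in a fixed strip around the real axis, where it is $O(\jb{|x|}^{-3})$ in $H^2$. So its Fourier transform decays exponentially, and the same holds with $xu$ in place of $u$. Cauchy's estimate in $\zeta$ gives $[r]^X(0)\preceq\ve$, and the same bound for the fields of $(x\varphi^0,x\psi^0)$.

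Let $\tilde r$ be the fields of $(S+1)(\varphi,\psi)$. This pair has the data $\partial_x(x\varphi^0,x\psi^0)$, so $[\tilde r]^Z(0)\preceq\ve$. By \eqref{comm}, its source is
\[
\big(-\partial_x(S+1)N_0-(S+2)N_1,\ \ (S+1)f_2+2F_2\big).
\]
By \eqref{alg2}, \eqref{L2} and \eqref{L1}, $\Lambda^{-1}[\tilde r]^Z$ obeys the asserted bound. Since $[S,\cD]=\cD-\gamma\cD^2$ and $r_2^\pm=-\partial_x(\psi\pm c\varphi)$, we have
\[
SR^\pm=\cD\tilde r^\pm+\partial_x\cD(\psi\pm c\varphi)\,\mathbf e_2-\gamma\cD^2r^\pm .
\]
The last two terms are $\preceq[r]^X$ by Lemma \ref{lem:alg}, and \eqref{L1} completes the proof.
\end{proof}

\subsection{Null form estimates}

We put
\[
\cR_i=[r]_i^X,\qquad\cS_i=[SR]_i^Y,\qquad\cF_i=[F]^Y_i+[F]_i^Z .
\]

\begin{lem}\label{lem:null}
Let $\mathcal B$ be one of the products $r_i^+r_j^-$, $r_i^-\partial_xr_j^+$, $r_i^+\partial_xr_j^-$. For $\theta\le\theta_0$,
\[
[\mathcal B]_1^X\lesssim\Big(\gamma L+\frac1{1+t}\Big)\cR_1\cR_2+\frac{\cS_1\cR_1+\cS_0\cR_2}{1+t}+\cF_1\cR_1+\cF_0\cR_2 .
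\]
\end{lem}

\begin{proof}
For $t\le1$ the bound $\cR_1\cR_2$ follows from \eqref{alg1}. Let $t\ge1$, and omit the component indices. Let $a$ be $r^+$ or $R^+$, and let $b=(\partial_t+c\partial_x)a$, which is $F$ or $\cD F$. Then
\[
(x-ct)a_x=Sa-tb,\qquad(x+ct)R^-_x=SR^--t\cD F .
\]
Eliminating $x$ and using $r^-=\gamma R^-+R_x^-$, we obtain
\[
r^-a_x=\gamma R^-a_x+\frac{(SR^-)a_x-R_x^-Sa}{2ct}+\frac{R_x^-b-(\cD F)a_x}{2c}.
\]
Also $r^-r^+=r^-R_x^++\gamma r^-R^+$. In each product we estimate the factor $R$, $SR$, $F$ or $\cD F$ in $Y$, if there is one, and the other factor in $X$. The claim follows from Lemma \ref{lem:alg}, since
\[
[uv]_1^X\lesssim[u]_1^Y[v]_0^X+[u]_0^Y[v]_1^X .
\]
The product $r^+\partial_xr^-$ is treated in the same way.
\end{proof}

\subsection{\emph{A priori} stability estimate}

We construct the solution as a series $\sum_{d\ge1}(\varphi,\psi,q)^{(d)}$ of terms that are homogeneous of degree $d$ in the data. The first term solves \eqref{lin} with $f=0$. For $d\ge2$ the data are zero, and $f^{(d)}$ is the part of degree $d$ of \eqref{source}, where $1/J=\sum_nB_1^n$. It involves only terms of lower degree. By induction, \eqref{alg1} and \eqref{L1} show that for $\theta<2\theta_0$ the series $[r^{(d)}]^X$ is bounded on $[0,T]$, and that $[F^{(d)}]^Y$, $[F^{(d)}]^Z$ and $[f^{(d)}]^X$ are integrable.

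Fix $d_0$. In this subsection $[u]^W$ stands for $\sum_{d\le d_0}[u^{(d)}]^W$. The preceding lemmas remain true for these finite sums, with constants independent of $d_0$: the linear estimates apply to each degree, and the product estimates to each pair of degrees.

For a nonincreasing radius $\theta(t)$ we set
\[
E(t)=\ve+\int_0^t\big([f]_1^X+[N_0]_1^X+L[N_1]_1^X\big)(t',\theta(t'))\dd t'.
\]
By Lemmas \ref{lem:radius}--\ref{lem:SR} there is $C_1$, independent of the function $\theta(\cdot)$, such that
\begin{equation}\label{boot}
\frac1\Lambda\Big(\sup_{[0,t]}(\cR_1+\cS_0)+\int_0^t|\theta'|(\cR_2+\cS_1)\Big)+\int_0^t\Big([F]_1^Y+\frac{\cF_1}L\Big)\le C_1E(t).
\end{equation}
We define the radius by the ODE
\begin{equation}\label{ode}
\theta'=-\frac{\theta_0}{10}\Big(\frac1{L(1+t)}+\gamma+\frac{\cF_0(t,\theta)}{3C_1L\ve}\Big),\qquad\theta(0)=\theta_0 .
\end{equation}
Its right side is Lipschitz in $\theta$, with a constant that is integrable in $t$.

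\begin{pro}\label{pro:apriori}
If $L\Lambda^2\ve$ is smaller than a fixed constant, then $\theta\ge\theta_0/2$ and $E\le2\ve$ on $[0,T]$.
\end{pro}

\begin{proof}
Suppose that $\theta\ge\theta_0/2$ and $E\le3\ve$ on $[0,t]$. By \eqref{boot} and \eqref{ode}, the radius has dropped by at most $(2+1+1)\theta_0/10<\theta_0/2$. Moreover,
\[
\gamma L+\frac1{1+t}\lesssim L|\theta'|,\qquad\cF_0\lesssim L\ve|\theta'| .
\]
Lemma \ref{lem:null} and \eqref{boot} now give
\begin{equation}\label{Bint}
\int_0^t[\mathcal B]_1^X\lesssim L\Lambda^2\ve^2 .
\end{equation}

Since $B=(r^--r^+)/(2c)$ and $\Lambda\ve$ is small, we have $[B]_1^X+[1/J-1]_1^X\lesssim\Lambda\ve$. Each of $N_0$, $\partial_xN_0$ and $N_0\partial_xB_2$ is a sum of products $\mathcal B$ multiplied by factors $r$, $1/J$ and smooth functions of $y$. So these terms obey \eqref{Bint} too. We also have $\int_0^t[B_iF_j]^X_1\lesssim\Lambda\ve^2$. By \eqref{H} and \eqref{source},
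\[
\int_0^t[N_2]_1^X\lesssim L\Lambda^2\ve^2,\qquad\int_0^t[H]_1^Y\lesssim\ve,\qquad\int_0^t[N_1]_1^X\lesssim\Lambda\ve^2 .
\]
Hence $E(t)\le\ve+CL\Lambda^2\ve^2\le2\ve$. Since $E$ and $\theta$ are continuous, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

\emph{Existence.} For $T$ as in the theorem, $\Lambda\lesssim|\log\ve|$, so $L\Lambda^2\ve\lesssim\delta_0$. We choose $\delta_0$ so small that Proposition \ref{pro:apriori} applies, and then $\ve_0$ so small that $T\ge e$. Let $d_0\to\infty$. At the radius $\theta_0/2$ the series for $r(t)$ converges absolutely, with a bound uniform in $t$, and those for $F$ and $f$ converge absolutely in $L^1_t$. So the sum solves \eqref{lin}--\eqref{source}, and
\begin{equation}\label{final}
\int_0^T\big([F]^Y+[f]^X\big)(t,\theta_0/2)\dd t\lesssim\ve .
\end{equation}
Integrating \eqref{trans} along characteristics gives $\|r\|_{L^\infty}\lesssim\ve$. Thus $J\ge1/2$ and \eqref{est1} holds.

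\emph{Smoothness.} Say that a function is of class $n$ if its derivatives $\partial_x^j\partial_y^i$ with $i\le n$ are bounded and continuous in $(x,y)$. The bounds are required to be uniform in $t$ for $r,\varphi,\psi$, and integrable in $t$ for $F,H,q_x$. All these functions are of class $0$. Suppose that they are of class $n$. Then $\varphi,\psi,r_2$ are of class $n+1$ by integration in $y$. So are $F_2$ and $q_x$, because $\partial_yF_2=-\partial_xF_1-(c^2)'\varphi_{xx}$ and $q_y=g\br'\varphi-\br H_2$. For each $y$, the pair $(J,U_1)$ solves
\[
J_t+\partial_xU_1=0,\qquad\partial_tU_1+\partial_x\frac{U_1^2-c^2}{J}=-\frac{c^2Jq_x+B_2(H_2-B_2H_1)}{1+B_2^2}.
\]
This system is strictly hyperbolic, with speeds $(U_1\pm c)/J$. By \eqref{H}, its right side contains no derivative of $(J,U_1)$, and its coefficients are of class $n+1$. Differentiable dependence on the parameter $y$ shows that $(J,U_1)$ is of class $n+1$, and then so are $F_1$ and $H$. By induction the solution is smooth.

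\emph{Decay.} Let $l\in\{0,1\}$. By \eqref{trans}, Proposition \ref{pro:lin}, \eqref{comm} and \eqref{final},
\[
\widehat{S^lr_1^\pm}(t,k,y)=\int e^{i(n\mp kt)c(y)}\,\beta^\pm(t,k,n)\dd n,\qquad\int\sup_{t\le T}|\beta^\pm|\dd n\le\frac{e(k)}K,
\]
where $\|e\|_{L^1\cap L^\infty}\lesssim\ve$. The $y$-derivatives of $S^l\varphi$ and $S^l\psi$ are combinations of $S^lr_1^\pm$ with smooth coefficients. Since $c'\ne0$, integration in $y$ gains a factor $\jb{n\mp kt}^{-1}$. Therefore
\[
\int_0^t\sup_y\big|\big(\widehat{S^l\varphi},\widehat{S^l\psi}\big)\big|\dd t'\lesssim\frac{e(k)}K\,\frac{\log(1+|k|t)}{|k|}.
\]
Integrating in $k$, without and with a factor $|k|$, we get
\[
\int_0^t\|S^l\varphi\|_{L^\infty}\lesssim\ve\log^2(2+t),\qquad\int_0^t\|\partial_xS^l(\varphi,\psi)\|_{L^\infty}\lesssim\ve\log(2+t).
\]
Now apply the identity
\[
t\,u(t,x,y)=\int_0^t\big((S+1)u\big)(t',t'x/t,y)\dd t'
\]
to $u=\varphi,\varphi_x,\psi_x$, and recall that $(S+1)\partial_x=\partial_xS$. Since $M_2=\varphi_x/J$, $v_2=v_1\varphi_x-\psi_x$ and $\rho-\br(x_2)=\br(y)-\br(y+\varphi)$, this proves \eqref{est2} and \eqref{est3} for $t\ge1$. For $t\le1$ they follow from $\|r\|_{L^\infty}\lesssim\ve$. \qed

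\section{Proof of Theorem \ref{thm2}}\label{sec3}

On $H_0^1(0,1)$ we define
\begin{equation}\label{ops}
\mathsf L_k=-\partial_y\br\,\partial_y+k^2\br,\qquad\mathsf E_k=-\partial_y^2+k^2-g\br',\qquad\sigma(k)=\inf_{\Phi\neq0}\frac{(\mathsf E_k\Phi,\Phi)}{(\mathsf L_k\Phi,\Phi)} .
\end{equation}

\subsection{Trapped waves}

Since $|m|<\mA$, there is a smooth $\Phi$ with $\Phi(0)=0$ and $\int(1-\br/\br(1))|\Phi'|^2<g\int\br'\Phi^2$. The weight on the left is $O(1-y)$. A logarithmic cutoff near $y=1$ therefore preserves the inequality and gives $\Phi(1)=0$. This shows that $\sigma(0)<c(1)^2$. The function $\sigma$ is continuous, and it is positive for large $k$. Hence $0<\sigma(k_*)<c(1)^2$ for some $k_*>0$.

For $\sigma<c(1)^2$, the operator $\mathsf E_k-\sigma\mathsf L_k$ is a regular Sturm--Liouville operator. Its lowest eigenvalue is simple, has negative derivative in $\sigma$, and vanishes at $\sigma=\sigma(k)$. So near $k_*$ the function $\sigma(k)$ is smooth, and there is a smooth family of real functions $\Phi_k\ne0$ with $\mathsf E_k\Phi_k=\sigma(k)\mathsf L_k\Phi_k$. We set $\psi^*=e^{-x^2}\Phi_{k_*}(y)\in\mathcal G$.

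\subsection{Failure of decay}

Suppose that solutions as in Theorem \ref{thm2} exist. Along a subsequence, $(\rho-\br,v,M-\bar M)/\ve_n$ converges weakly-$*$ to a bounded triple $(\varrho,u,b)$. In the conservation form of \eqref{mhd} the quadratic terms vanish in the limit. Thus
\[
\varrho_t=-\br'u_2,\qquad b_t=\partial_1u,\qquad\operatorname{curl}(\br u_t-\partial_1b+g\varrho\,\mathbf e_2)=0,\qquad\operatorname{div}u=0,
\]
with $u_2=0$ on the walls. It follows that
\[
\mathsf L_k\partial_t^2\hat u_2+k^2\mathsf E_k\hat u_2=0,\qquad u_2(0)=-\psi_x^*,\qquad\partial_tu_2(0)=0
\]
in the sense of distributions. Also $\|u_2(t)\|_{L^\infty}\le C(1+t)^{-\alpha}$.

Take a smooth cutoff $\chi$ near $k_*$, and define $V(t,x)$ by $\hat V=\chi(k)\int_0^1\hat u_2\,\mathsf L_k\Phi_k\dd y$. This is a convolution in $x$ with a Schwartz kernel, so $\|V(t)\|_{L^\infty}\lesssim(1+t)^{-\alpha}$. Because $\partial_2u_2=-\partial_1u_1$, the frequency-localized $u_2$ is Lipschitz, and we may integrate by parts in $y$. We get
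\[
\hat V(t,k)=\hat V(0,k)\cos\big(k\sqrt{\sigma(k)}\,t\big),\qquad0\ne\hat V(0,\cdot)\in C_c^\infty .
\]
Hence $\|xV(t)\|_{L^2}\lesssim1+t$, and averaging in $t$ shows that $\limsup_{t\to\infty}\|V(t)\|_{L^2}>0$. On the other hand, splitting the integral at $|x|=t^{\alpha+1/2}$ gives $\|V(t)\|_{L^2}^2\lesssim t^{1/2-\alpha}\to0$. This is a contradiction. \qed

\section{The linear damping estimate}\label{sec4}

This section proves Proposition \ref{pro:lin}. We use the time variable $\tau=|k|t$ on the whole real line, and the transform $\int e^{is\tau}u(\tau)\dd\tau$. Thus $s=i\partial_\tau$ is the phase speed. We write
\[
Q=1+\br\,\partial_\tau^2=1-s^2/z^2,\qquad\xi=z-s,\qquad\cA_K=L^1(\R_\tau;A_K).
\]
The spaces $A_K^+$ and $\cA^+_K$ are defined in the same way with the weight $\jb{n/K}^{1/2}$. We call $u$ \emph{retarded} if $\tau\mapsto u(\tau)$ is bounded and continuous with values in $C^1_b$ and tends to $0$ as $\tau\to-\infty$.

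A \emph{multiplier} is a function $b_0(z)+b_1(z,s)$ with $b_0\in H^2(I)$ and $b_1\in H^1(\R_s;H^2(I))$. The second term acts by convolution with a kernel in $L^1(\R_\tau;H^2)$. So multipliers preserve retarded functions, and they are bounded on $\cA_K$ and $\cA_K^+$ uniformly in $K$.

We shall often solve a linear problem up to a residual whose norm is at most half that of the source. Repeating the construction on the residual and summing gives an exact solution with the same type of bound. We call this \emph{iteration}.

\subsection{Reduction to a problem on the whole time axis}

\begin{pro}\label{pro:res}
Assume \eqref{notrap}. For $k\in\R$ and $\eta_1,\eta_2\in\cA_K$, the problem
\begin{equation}\label{res}
Q\Phi_y-p=\eta_1,\qquad p_y-(k^2Q-g\br')\Phi=K\eta_2,\qquad\Phi|_{y=0,1}=0
\end{equation}
has a solution with $\Phi$ and $\Phi_\tau$ retarded and $\|p\|_{\cA_K}+K\|Q\Phi\|_{\cA_K^+}\lesssim\|\eta\|_{\cA_K}$.
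\end{pro}

On a time interval where $\eta=0$, a solution satisfies $\mathsf L_k\Phi_{\tau\tau}+\mathsf E_k\Phi=0$, with the operators \eqref{ops}. The energy $(\mathsf L_k\Phi_\tau,\Phi_\tau)+(\mathsf E_k\Phi,\Phi)$ is then constant, and it is positive definite by \eqref{notrap}. Hence the retarded solution is unique, and it vanishes for $\tau\le0$ if $\eta$ does.

\begin{proof}[Proof of Proposition \ref{pro:lin}]
We omit the hats. Take $\chi\in C_c^\infty(\R)$ with $\chi=1$ near $0$, and put
\[
\varphi^a=\chi(|k|t)(\varphi^0-ikt\psi^0),\qquad\psi^a=i\varphi^a_t/k .
\]
This pair has the given data. Its force and the term $(|k|/K)g\br'\varphi^a$ have norm $\lesssim|k|\,\|r(0)\|_k$, and they vanish for $t\gtrsim1/|k|$. After subtracting it, we may assume that the data are zero.

Extend $f$ by zero outside the given time interval. Then $\Phi=ik\varphi$ and $p=-ikq$ solve \eqref{res} with $\eta=\br(f_1,-ikf_2/K)$, and they vanish for $\tau\le0$. So they form the retarded solution. Since $F_1=c^2(p+\eta_1)$ and $F_2=-ikc^2Q\Phi$, the claim follows from Proposition \ref{pro:res}.
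\end{proof}

\subsection{A model problem on a half-line}

In this subsection $\cA$ and $\cA^+$ are the spaces with $K=1$ and with $I$ replaced by $[0,\infty)$.

\begin{lem}\label{lem:model}
For $\omega_1,\omega_2\in\cA$, the problem
\begin{equation}\label{model}
\xi\Psi_z-\varpi=\omega_1,\qquad\varpi_z-\xi\Psi=\omega_2\quad(z>0),\qquad\Psi|_{z=0}=0
\end{equation}
has a solution with $\Psi$ retarded and $\|\varpi\|_{\cA}+\|\xi\Psi\|_{\cA^+}+\sup_\tau\|\Psi\|_{C^1}\lesssim\|\omega\|_{\cA}$.
\end{lem}

\begin{proof}
(1) \emph{The whole line.} Extend $\omega$ to $z\in\R$ with comparable norm, and let $\check u(\tau,n)$ denote the Fourier transform in $z$. Then $\xi$ acts as $-i\partial$, where $\partial=\partial_\tau-\partial_n$. The equations become
\[
\partial(n\check\Psi)=\check\varpi+\check\omega_1,\qquad\partial\check\Psi=-n\check\varpi-i\check\omega_2 .
\]
Put $\mathsf h=(n\check\omega_1-i\check\omega_2)/\jb n$ and $\mathsf b(\tau,n)=\int_0^\infty\mathsf h(\tau-t,n+t)\dd t$, so that $\partial\mathsf b=\mathsf h$. A solution is given by
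\[
\check\Psi=\frac{\mathsf b}{\jb n},\qquad\check\varpi=\frac{n\mathsf h}{\jb n}-\frac{\mathsf b}{\jb n^3}-\check\omega_1,\qquad(\xi\Psi)^\vee=-i\Big(\frac{\mathsf h}{\jb n}+\frac{n\mathsf b}{\jb n^3}\Big).
\]
For every $n$ we have $\int|\mathsf b|\dd\tau\le\|\mathsf h\|_{L^1}$. For every $\tau$ we have $\int|\mathsf b|\dd n\le\int_{-\infty}^\tau\|\mathsf h\|_{L^1_n}$. So this solution is retarded and satisfies the required bounds.

It remains to remove the trace $\beta=\Psi|_{z=0}$. We know that $s\beta=-(\xi\Psi)|_{z=0}\in L^1_\tau$. Transforming in $\tau$, we also have
\begin{equation}\label{trace}
\beta(s)=\int\mathsf h(s,\nu)\,L_\nu(s)\dd\nu,\qquad L_\nu(s):=\int_0^\infty\frac{e^{ist}}{\jb{t-\nu}}\dd t .
\end{equation}
Take $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and a large constant $s_1$. Write $\beta=\beta_0+\beta_\infty$, where $\beta_0=\chi(s/s_1)\beta$.

(2) \emph{Large phase speeds.} We have $\|s\beta_\infty\|_{L^1_\tau}+s_1\|\beta_\infty\|_{L^1_\tau}\lesssim\|\omega\|_{\cA}$, uniformly in $s_1$. We subtract the pair $\Psi=\beta_\infty e^{-z}$, $\varpi=\xi\Psi_z$. It satisfies the required bounds and the first homogeneous equation. In the second equation it leaves the residual $\beta_\infty e^{-z}$, whose norm is $O(s_1^{-1})\|\omega\|_{\cA}$. We fix $s_1$ so that iteration applies.

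(3) \emph{Bounded phase speeds.} Let $\mathsf K_0$ be the modified Bessel function, and let $\ell(s)=\mathsf K_0(-s-i0)$. By \eqref{trace} and Lemma \ref{lem:log}, $\alpha(s)=\beta_0(s)/\ell(s)$ is the transform of a function $\alpha(\tau)$ with $\|\alpha\|_{L^1_\tau}\lesssim\|\omega\|_{\cA}$. This is the only step that requires the weight $w$. We subtract
\[
\Psi=\alpha(s)\,\mathsf K_0(\xi-i0),\qquad\varpi=\xi\Psi_z .
\]
This pair solves the homogeneous equations, and its trace is $\beta_0$.

Only the values $\xi>-2s_1$ occur. So we may replace $\mathsf K_0(\xi-i0)$ by a function $\mathsf k(\xi)$ that is smoothly cut off below $-2s_1$. In the variables $(\tau,n)$, the product $\alpha(s)\mathsf k(\xi)$ is $\check{\mathsf k}(n)\,\alpha(\tau+n)$. The function $\mathsf k$ decays exponentially, and near $0$ it equals $-\mathsf I_0(\xi)\log(\xi-i0)$ plus a smooth function. Hence the Fourier transforms of $\xi\mathsf k$ and $\xi\mathsf k'$ are $O(\jb n^{-2})$, which gives the bounds for $\xi\Psi$ and $\varpi$. Moreover, $\mathsf k'$ is a cutoff of $-(\xi-i0)^{-1}=-i\int_0^\infty e^{-it\xi}\dd t$ plus an $L^1$ function. So $\jb n\check{\mathsf k}(n)$ is bounded and tends to $0$ as $n\to+\infty$. Therefore $\Psi$ is retarded and obeys the $C^1$ bound.
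\end{proof}

The map $u\mapsto\bar u(\tau,-z)$ anticommutes with $\xi$ and preserves retarded functions. So the lemma also holds on $(-\infty,0]$.

\subsection{High horizontal frequencies}\label{sec:high}

We prove Proposition \ref{pro:res} for $|k|\ge k_0$, where $k_0$ is a large constant. Let $\mu(z)=-\mathrm dy/\mathrm dz>0$.

(1) \emph{Gluing.} We first solve
\begin{equation}\label{glue}
\xi\Psi_z-\varpi=\omega_1,\qquad\varpi_z-K^2\mu^2\xi\Psi=K\omega_2\quad\text{in }I,\qquad\Psi|_{\partial I}=0,
\end{equation}
with $\Psi$ retarded and $\|\varpi\|_{\cA_K}+K\|\xi\Psi\|_{\cA_K^+}\lesssim\|\omega\|_{\cA_K}$.

Cover $I$ by finitely many relatively open intervals $I_j$ of small length $\delta$. On $I_j$ we can write $\mu^2=\mu_j^2+e_j$, where $\mu_j$ is a constant and $\|e_j\|_{H^1(\R)}\lesssim\delta^{1/2}$. Consider the equations \eqref{glue} with the coefficient $\mu_j^2+e_j$ on a half-line. We take $(-\infty,c(0)]$ if $c(0)\in I_j$, and $[c(1),\infty)$ otherwise. If $e_j=0$, a common translation of $z$ and $s$, followed by a dilation by $K\mu_j$, reduces this problem to \eqref{model}. For small $\delta$, independent of $K$, the term $e_j$ is then included by iteration.

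Let $(\varpi_j,\Psi_j)$ be the resulting solutions for an extension of $\omega$, and let $\chi_j$ be a partition of unity subordinate to the $I_j$. Then $\sum_j\chi_j(\varpi_j,\Psi_j)$ satisfies the boundary conditions. Its residuals are $\sum_j\chi_j'\xi\Psi_j$ and $K^{-1}\sum_j\chi_j'\varpi_j$, whose norms are $O(K^{-1})\|\omega\|_{\cA_K}$. For large $K$, iteration solves \eqref{glue}.

(2) \emph{The problem without gravity.} Write $1=\chi_+(s)+\chi_-(s)$, where $\chi_-\in C_c^\infty(-\infty,0)$ equals $1$ near $-I$. The functions
\[
b(z,s)=\frac{z+s}{(s+i)z^2}\qquad\text{and}\qquad\chi_+/b
\]
are multipliers, and $Q=b\,(s+i)\,\xi$. Solve \eqref{glue} with $\omega=(\chi_+/b)(-\mu\eta_1,\mu^2\eta_2)$, and set $\Phi=(s+i)^{-1}\Psi$ and $p=-b\varpi/\mu$. Then $\Phi$ and $\Phi_\tau$ are retarded, $Q\Phi=b\,\xi\Psi$, and
\[
Q\Phi_y-p=\chi_+\eta_1,\qquad p_y-k^2Q\Phi=K\chi_+\eta_2+\mu^{-1}(b/\mu)_z\varpi+(K^2-k^2)Q\Phi .
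\]
The source $\chi_-\eta$ is treated by complex conjugation, which preserves \eqref{res} and sends $s$ to $-s$. Adding the two solutions, we solve \eqref{res} for $g=0$ up to a residual of norm $O(K^{-1})\|\eta\|_{\cA_K}$.

(3) \emph{Gravity.} Take $\chi_1\in C_c^\infty(\R\setminus\{0\})$ with $\chi_1=1$ near $\pm I$, and let $\varkappa(s)=g\chi_1(s)/s^2$. Since $Q_y=-\br's^2$,
\begin{equation}\label{grav}
(\varkappa Q\Phi)_y+g\br'\Phi=\varkappa\,Q\Phi_y+g\br'\,\frac{1-\chi_1}{Q}\,Q\Phi .
\end{equation}
Here $(1-\chi_1)/Q$ is a multiplier, so the right side is $O(\|\eta\|_{\cA_K})$. If we replace $p$ by $p+\varkappa Q\Phi$, we solve \eqref{res} with gravity, again up to a residual of norm $O(K^{-1})\|\eta\|_{\cA_K}$. Iteration completes the proof for $|k|\ge k_0$.

\subsection{Bounded horizontal frequencies}

Let $|k|\le k_0$. The norms of $A_K$ are now equivalent, and we drop the index. By \eqref{grav} and iteration, if Proposition \ref{pro:res} holds at one point $(k,g)$, then it holds uniformly in a neighborhood. By compactness we may fix $(k,g)\in[-k_0,k_0]\times[0,g_1]$.

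For $V\in\cA$, Section \ref{sec:high} gives a unique retarded solution of
\begin{equation}\label{T}
Q\Phi_y=p,\qquad p_y-(k_0^2Q-g\br')\Phi=(k^2-k_0^2)V,\qquad\Phi|_{y=0,1}=0 .
\end{equation}
Put $\cT V=Q\Phi$. The operator $\cT:\cA\to\cA^+$ is linear and bounded, and it commutes with translations in $\tau$. So it has a symbol $\cT(s)$, acting on $A$. To solve \eqref{res} it suffices to invert $1-\cT$ on $\cA$. For large $|s|$, \eqref{T} is a regular boundary value problem for $s^2\Phi$ whose coefficients are analytic in $s^{-2}$. Hence $\cT(s)$ is analytic at $s=\infty$.

\begin{lem}\label{lem:inj}
The operator $1-\cT(s_0)$ is injective for every $s_0\in\R\cup\{\infty\}$.
\end{lem}

\begin{proof}
Let $V_0=\cT(s_0)V_0$. If $s_0=\infty$, then $V_0=-\br\,\Phi$ with $\Phi\in H_0^1$ and $\mathsf L_k\Phi=0$, so $V_0=0$.

Let $s_0\in\R$. Solve \eqref{T} with $V=\chi(s)V_0$, where $\chi\in C_c^\infty$ and $\chi(s_0)=1$. We have $Q\Phi\in\cA^+\subset L^1_\tau C^{1/2}$, and $(p-\varkappa Q\Phi)_y\in\cA$ by \eqref{grav}. After the transform in $\tau$, the functions $p$ and $Q\Phi$ are therefore continuous in $s$ with values in $C^{1/2}[0,1]$. In particular $\Phi$ is continuous in $(y,s)$ where $Q\ne0$. Because $\Phi$ is retarded, $\Phi_y(\tau)=\int_0^\infty c\sin(ct)\,p(\tau-t)\dd t$. Inserting $e^{-\delta t}$ and letting $\delta\downarrow0$, we obtain
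\begin{equation}\label{cauchy}
\Phi(y,s)=\int_0^y\frac{p(y',s)}{Q(y',s+i0)}\dd y'\qquad\text{for }|s|\ne c(0),\,c(y).
\end{equation}
At $s=s_0$ we have $Q\Phi=V_0$. Where $Q\ne0$, the boundary conditions hold and
\[
Q\Phi_y=p,\qquad p_y=(k^2Q-g\br')\Phi .
\]
Consequently
\begin{equation}\label{id}
(p\bar\Phi)_y=Q(|\Phi_y|^2+k^2|\Phi|^2)-g\br'|\Phi|^2 .
\end{equation}

If $|s_0|>c(0)$, then $Q<0$. If $|s_0|<c(1)$, then $Q\ge1-\br/\br(1)$ and \eqref{notrap} applies. In both cases, integrating \eqref{id} gives $\Phi=0$.

Now let $|s_0|=c(y_0)$ with $y_0\in[0,1]$. We claim that $p(y_0)=0$. If $0<y_0<1$, then $\operatorname{Im}(p\bar\Phi)=0$ on both sides of $y_0$, by \eqref{id} and the boundary conditions. By \eqref{cauchy} and the H\"older continuity of $p$, this quantity jumps by $\pm\pi|p(y_0)|^2/Q_y(y_0)$ at $y_0$, and the claim follows. If $y_0\in\{0,1\}$ and $p(y_0)\ne0$, the integral \eqref{cauchy} with $y=1$ diverges logarithmically as $s\to s_0$. This contradicts $\Phi(1,s)=0$.

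Thus $\Phi_y=O(|y-y_0|^{-1/2})$, and $\Phi$ is continuous. Then $p$ is Lipschitz, and so is $\Phi$. If $y_0=1$, we have $Q=1-\br/\br(1)$, and \eqref{id} and \eqref{notrap} give $\Phi=0$. If $y_0<1$, we have $Q<0$ on $(y_0,1]$, and \eqref{id} gives $\Phi=0$ there. On $[0,y_0)$ we have
\[
\Phi_y=Q^{-1}\int_{y_0}^y(k^2Q-g\br')\Phi,\qquad\text{so}\qquad|\Phi_y(y)|\lesssim\sup_{[y,y_0]}|\Phi| .
\]
Since $\Phi(y_0)=0$, Gronwall's inequality gives $\Phi=0$. In all cases $V_0=0$.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{pro:res}]
The embedding $A^+\subset A$ is compact. On $A$ there are finite-rank operators that converge strongly to the identity: dilate slightly about the midpoint of $I$, mollify, and approximate in $C^1$ by polynomials. Hence there is a finite-rank operator $\mathsf P$ on $A$ such that $(1-\mathsf P)\cT$ has norm at most $1/2$ on $\cA$. With $\mathcal W=(1-(1-\mathsf P)\cT)^{-1}$ we have
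\[
1-\cT=(1-\mathsf P\cT\mathcal W)\,\mathcal W^{-1}.
\]
It suffices to invert $1-\mathsf P\cT\mathcal W$ on $L^1(\R_\tau;\operatorname{Ran}\mathsf P)$, where its symbol is a finite matrix. The entries are Fourier multipliers of $L^1(\R)$ and are analytic at infinity. So each is a constant plus the transform of an $L^1$ function. By Lemma \ref{lem:inj}, the determinant does not vanish on $\R\cup\{\infty\}$. By Wiener's lemma its reciprocal has the same form. Therefore $1-\cT$ is invertible on $\cA$.
\end{proof}

\appendix
\section{Analytic tools}\label{app}

Let $\|\cdot\|_{\mathbb W}$ be the norm of the algebra $\mathbb W$ of Fourier transforms of $L^1(\R)$. We recall that $\mathsf K_0(\xi)+\mathsf I_0(\xi)\log\xi$ is entire, and that $\mathsf K_0,\mathsf I_0>0$ on $(0,\infty)$. Hence
\[
\ell(s)=\mathsf K_0(-s-i0)=\mathsf K_0(|s|)+i\pi\mathsf I_0(s)1_{s>0}
\]
never vanishes. Near $0$ we have $\ell=\log(1/|s|)+O(1)$ and $s\ell'=O(1)$.

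\begin{lem}\label{lem:log}
Let $\chi\in C_c^\infty(\R)$, and let $L_\nu$ be as in \eqref{trace}. Then $\|\chi L_\nu/\ell\|_{\mathbb W}\le C_\chi w(\nu)$ for all $\nu\in\R$.
\end{lem}

\begin{proof}
If $G$ has compact support and is $C^1$ away from $0$, then
\begin{equation}\label{critW}
\|G\|_{\mathbb W}\lesssim\sum_j\omega_j,\qquad\omega_j:=\sup_{2^{-j-1}\le|s|\le2^{-j+1}}\big(|sG'(s)|+|G(s)-G(-s)|\big).
\end{equation}
To see this, apply a dyadic partition of unity to the odd part of $G$ and to the derivative of its even part. This writes $G$ as a sum of functions supported in $|s|\le2^{-j+1}$ with Lipschitz constant $\lesssim2^j\omega_j$. By scaling, each has norm $\lesssim\omega_j$.

For $G=\chi/\ell$ we have $\omega_j\lesssim j^{-2}$ as $j\to\infty$, so $\chi/\ell\in\mathbb W$. Let $e(t)=1_{t>0}(1-e^{-t})/t$. Its transform is $\ell_0(s)=\log(1+i/s)$ for $\operatorname{Im}s\ge0$. The function $\ell-\mathsf I_0\ell_0$ is smooth on $\R$, so also $\chi\ell_0/\ell\in\mathbb W$.

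Put $\delta=1/(1+|\nu|)$. The function $e^{-i\nu s}L_\nu(s)$ is the transform of $1_{t>-\nu}/\jb t$. Up to an error that is bounded in $L^1$ uniformly in $\nu$, the latter equals
\[
e(t)+e(-t)e^{\delta t}\quad\text{if }\nu\ge0,\qquad e(t)-e(t)e^{-\delta t}\quad\text{if }\nu<0 .
\]
So it remains to bound $G=\chi(s)\,\ell_0(\pm s+i\delta)/\ell(s)$. Let $j_1=2+\log_2(1/\delta)$. The terms of \eqref{critW} with $j\le1$ contribute $O(1)$. For $1<j\le j_1$, we have $\ell_0(\pm s+i\delta)=\log(1/|s|)+O(1)$, and the derivative of this function is $O(1/|s|)$. Hence $\omega_j\lesssim1/j$. For $j>j_1$, the function is $O(j_1)$ and its derivative is $O(1/\delta)$. Hence $\omega_j\lesssim j_1/j^2+2^{j_1-j}$. Summing, we get $\|G\|_{\mathbb W}\lesssim1+\log j_1\lesssim w(\nu)$.
\end{proof}

\end{document}
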